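# Simultaneous confidence bands under cube root asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximal deviation of local constant and local linear M-estimators whose criterion is a step function of the parameter. Examples are maximum score estimators of varying coefficients, local empirical risk minimizers of decision boundaries, and modal regression estimators. These estimators have no Bahadur representation, and their distribution theory has so far been pointwise. For a general class of nonstationary time series, and in every dimension of the parameter and of the index, we approximate the law of the maximal deviation by that of the maximizers of a Gaussian field, with a polynomial error bound. We deduce a Gumbel limit and prove that a wild bootstrap gives simultaneous confidence bands with asymptotically exact coverage. The main tool is an anti-concentration inequality for the locations of near-maxima which is uniform over a growing index set.

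## 1. Introduction

An estimated curve is hard to interpret until one knows which of its features could be due to noise. Simultaneous confidence bands (SCB) answer this question, and they are available for many models; see Bickel and Rosenblatt (1973), Wu and Zhao (2007), Karmakar, Richter and Wu (2022), Cattaneo, Feng and Shigida (2024) and Luo and Zhou (2026). In all of these works the estimator is, to first order, a weighted sum.

This paper constructs bands for estimators that have no such expansion. We observe $D_i=(X_i,(W_{il},Z_{il})_{l\le l_0})$ at design points $t_i\in[0,1]^q$, $i=1,\dots,n$, where $X_i\in\mathbb R^d$ and $W_{il},Z_{il}\in\mathbb R$. The target is a smooth function $\theta:[0,1]^q\to\mathbb R^d$ such that $\theta(t_i)$ maximizes the expectation of the score

$$S_i(z)=\sum_{l=1}^{l_0}W_{il}\,I\{Z_{il}\le X_i^\top z\},\qquad z\in\mathbb R^d. \tag{1}$$

It is estimated by maximizing a kernel-weighted sum of the scores. The observations may be dependent and nonstationary.

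Scores of the form (1) define the maximum score estimator [Manski (1975)], empirical welfare maximization [Kitagawa and Tetenov (2018)] and modal regression [Chernoff (1964), Lee (1989)]. Whether the coefficients of a binary choice model are constant in time, or whether an optimal treatment threshold is linear in the covariates, are questions about the whole function $\theta$. Pointwise intervals do not answer them.

For a finite-dimensional parameter, Kim and Pollard (1990) showed that such estimators converge at the cube root rate to the maximizer of a Gaussian process with quadratic drift. Seo and Otsu (2018) extended this to kernel-localized criteria and stationary mixing data, at a fixed point. The ordinary bootstrap fails [Abrevaya and Huang (2005)], and Cattaneo, Jansson and Nagasawa (2020) repaired it, again at a fixed point. Rates of distributional approximation for maximum score estimators are the subject of the recent preprint arXiv:2612.50438. In several dimensions, even continuity of the limiting distribution function was proved only recently, by Cattaneo, Cox, Jansson and Nagasawa (2025).

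The closest uniform result is the Gumbel limit of Durot, Kulikov and Lopuhaä (2012) for Grenander-type estimators. It rests on the formulas of Groeneboom (1989) for one-dimensional Brownian motion with parabolic drift. Another approach is to change the estimator so that Gaussian limits return, by smoothing [Horowitz (1992)] or by a convex surrogate loss [Liu, Liu, Sasaki and Wan (2025)]. We know of no distributional result for the maximal deviation of the local maximizer of (1), even for independent data with $d=q=1$.

There are two obstacles.

(i) The location of a maximum is a discontinuous functional. Along a continuum of indices the maximizer jumps, so ties do occur, and a uniform approximation of the criterion does not give one of the estimator. The anti-concentration bounds of Imaizumi and Otsu (2020) and Belloni, Fang and Shen (2024) concern one difference of two maxima, and they deteriorate when the two index sets touch.

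(ii) No explicit tail expansion is known for the limiting maximizer when the local fit has several parameters.

For (i), we show that a translation and a small Cameron–Martin shift turn a near-maximum close to the edge of the band into a clear maximum beyond it. For (ii), we show that a convexity property upgrades a large deviation estimate to the tail ratios that an extreme value limit requires. The outcome is a Gaussian approximation with a polynomial rate, a Gumbel limit and an asymptotically exact bootstrap band, for all $d$ and $q$.

Section 2 defines the estimator and the dependence condition. Section 3 states the Gaussian approximation and the Gumbel limit. Section 4 gives the bootstrap, and Section 5 contains the proofs.

## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm and $\ell=\log n$. Positive constants $c,C$ do not depend on $n$ and may change from line to line, and $n$ is always large. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$. Such bounds will be uniform in all indices, so polynomially many of these events may be intersected.

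### 2.1. The local estimator

Fix $p\in\{0,1\}$. Let $\mathcal P$ be the space of polynomials $s(v)=s_0+s_1v$ from $\mathbb R^q$ to $\mathbb R^d$, with $s_1=0$ if $p=0$. We identify $s$ with its coefficient vector, and a vector of $\mathbb R^d$ with a constant polynomial. Let $\mathcal B_y=\{s\in\mathcal P:|s|\le y\}$.

For a kernel $K$ and a bandwidth $b=b_n$, put $v_i=v_i(t)=(t_i-t)/b$ and $K_i(t)=K(v_i(t))$. For $t\in\mathcal T_n=[b,1-b]^q$, let $\hat\vartheta_t$ be any maximizer of

$$\mathbb S(t,\vartheta)=\sum_{i=1}^nK_i(t)\,S_i(\vartheta(v_i))$$

over $\vartheta\in\mathcal B_{C_1}$, where $C_1>\sup_t|\theta(t)|$ is fixed. The estimator is $\hat\theta(t)=\hat\vartheta_t(0)$. Our results hold for every choice of maximizer, with inner or outer probabilities if the choice is not measurable. Set

$$N=nb^q,\qquad r=N^{1/3},\qquad \rho=rb^{p+1},\qquad R=\ell^3 .$$

Here $1/r$ is the pointwise stochastic error, and $\rho$ is the size of the bias relative to it.

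### 2.2. The dependence condition

We assume $D_i=G_{i,n}(\dots,\varepsilon_{i-1},\varepsilon_i)$, where the $\varepsilon_j$ are i.i.d. and the $G_{i,n}$ are measurable. Let $D_i^{(k)}$ be obtained by replacing all $\varepsilon_j$, $j\le i-k$, by independent copies. We require

$$\mathbb E\min\{|D_i-D_i^{(k)}|,1\}\le C\chi^k\quad\text{for all } i,k,n,\text{ with some }\chi\in(0,1). \tag{2}$$

This is a truncated form of the geometric moment contraction of Wu and Shao (2004). It requires no smoothness of $G_{i,n}$ in $i$.

## 3. Main results

### 3.1. Assumptions

Let $U_{il}=Z_{il}-X_i^\top\theta(t_i)$ and $\xi_i(z)=S_i(\theta(t_i)+z)-S_i(\theta(t_i))$. The following conditions hold uniformly in $i$ and $n$.

**(A1)** $|X_i|\le1$ and $|W_{il}|\le1$. The function $\theta$ is Lipschitz if $p=0$ and has a Lipschitz derivative if $p=1$.

**(A2)** Given $X_i=x$, each $U_{il}$ has a density $f_{il}(\cdot|x)\le C$. The functions $\mu_{ik}(u,x)=\sum_l\mathbb E[W_{il}^k\mid U_{il}=u,X_i=x]f_{il}(u|x)$ satisfy

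$$|\mu_{i1}(u,x)+\gamma_i(x)u|\le Cu^2,\qquad|\mu_{i2}(u,x)-\sigma_i^2(x)|\le C|u|,$$

where $|\gamma_i|\le C$ and $c\le\sigma_i^2\le C$.

**(A3)** $\mathbb E\xi_i(z)\le-c\min(|z|^2,1)$ for all $z$.

**(A4)** Condition (2) holds, and $\mathbb P(|U_{il}|\le\delta,|U_{jl'}|\le\delta)\le C\delta^2$ for $(i,l)\ne(j,l')$ and $\delta>0$.

**(A5)** The design is deterministic. For some continuous $\pi:[0,1]^q\to(0,\infty)$, the discrepancy

$$\sup_{t\in[0,1]^q}\Big|\frac1N\sum_i\frac{\phi(v_i(t))}{\pi(t_i)}-\int\phi(v)I\{t+bv\in[0,1]^q\}\,dv\Big|$$

tends to zero for every continuous $\phi$ of compact support. It is $O(1/r)$ for $\phi=K$ and for the coordinates of $vK(v)$.

**(K1)** $K$ is a Lipschitz probability density on $\mathbb R^q$, $K(v)=K(-v)$, and $K(v)=0$ for $|v|\ge1$. Moreover $N\ge n^{c}$ and $\rho\to0$.

Condition (A2) describes the score near the boundary $U_{il}=0$, and (A3) is an identification condition. The second part of (A4) holds when pairs of the $U_{il}$ have bounded joint densities. Condition (A5) holds for $t_i=i/n$ with $\pi=1$. By Bernstein's inequality it also holds almost surely for an i.i.d. design with continuous positive density $\pi$, so i.i.d. samples with a random index are covered by conditioning.

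**Example 1 (maximum score).** Let $Y_i=I\{X_i^\top\theta(t_i)-Z_i\ge e_i\}$, where $e_i$ has median zero given $(X_i,Z_i)$. Take $l_0=1$ and $W_i=2Y_i-1$. Suppose that $f_i(u|x)$ is bounded, Lipschitz in $u$ and bounded below at $u=0$. Suppose also that $\varpi_i(u,x)=\mathbb P(Y_i=1\mid U_i=u,X_i=x)$ has two bounded derivatives in $u$, with $\partial_u\varpi_i(0,x)\le-c$.

Then (A2) holds with $\sigma_i^2=f_i(0|x)$ and $\gamma_i=-2f_i(0|x)\partial_u\varpi_i(0,x)$. The median restriction gives $u\mu_{i1}(u,x)\le0$, so $\mathbb E\xi_i(z)\le-c\,\mathbb E\min\{(X_i^\top z)^2,1\}$. Thus (A3) holds if the eigenvalues of $\mathbb EX_iX_i^\top$ are bounded below.

**Example 2 (decision boundaries).** Take $d=l_0=1$ and $X_i=1$, and let $W_i$ be a class label or a bounded inverse-propensity weighted outcome. Then the graph of $\theta$ is the optimal boundary in the space of the $q+1$ features $(t_i,Z_i)$.

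**Example 3 (modal regression).** The score $I\{Y_i-c\le X_i^\top z<Y_i+c\}$ has the form (1) with $l_0=2$.

### 3.2. Gaussian approximation of the maximal deviation

Fix a finite set $\mathcal A=-\mathcal A$ of nonzero vectors in $\mathbb R^d$ and a positive Lipschitz weight $w$ on $[0,1]^q$. Put

$$\lambda(t,s)=\max_{a\in\mathcal A}\frac{a^\top s_0}{w(t)},\qquad T_n=r\sup_{t\in\mathcal T_n}\lambda\big(t,\hat\theta(t)-\theta(t)\big).$$

Define

$$H_i=\mathbb E[\gamma_i(X_i)X_iX_i^\top],\qquad\psi_i(z)=\mathbb E[\sigma_i^2(X_i)|X_i^\top z|].$$

Let $B_1,\dots,B_n$ be independent, continuous, centered Gaussian fields on $\mathbb R^d$ with covariances

$$\Gamma_i(z,z')=\{\psi_i(z)+\psi_i(z')-\psi_i(z-z')\}/2 .$$

Set $\mathbb Z=\mathbb G-Q$, where

$$\mathbb G(t,s)=\frac1{\sqrt N}\sum_iK_i(t)B_i(s(v_i)),\qquad Q(t,s)=\frac1{2N}\sum_iK_i(t)\,s(v_i)^\top H_i\,s(v_i).$$

The Gaussian counterpart of $T_n$ is

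$$M_n=\sup\{\lambda(t,s):t\in\mathcal T_n,\ s\text{ maximizes }\mathbb Z(t,\cdot)\text{ over }\mathcal P\}.$$

**Theorem 1.** *Under (A1)–(A5) and (K1),*

$$\sup_x|\mathbb P(T_n\le x)-\mathbb P(M_n\le x)|\le C\big(\ell^4N^{-1/21}+\ell^3\rho^{1/5}\big).$$

**Remark 1.** The law of $M_n$ depends only on the marginal laws of the $D_i$. No long-run variance appears, because two nearby observations are rarely both close to the boundary. The quantities $H_i$ and $\psi_i$ may change abruptly with $i$.

### 3.3. The Gumbel limit

For a limit law we add a local stationarity condition.

**(A6)** There are matrices $H(t)$ and norms $\psi(t,\cdot)$, continuous in $t$, such that

$$\max_i\Big\{|H_i-H(t_i)|+\sup_{|z|\le1}|\psi_i(z)-\psi(t_i,z)|\Big\}\to0 .$$

Let $G_t$ be the centered Gaussian field on $\mathcal P$ with $G_t(0)=0$ and

$$\mathbb E\{G_t(s)-G_t(s')\}^2=\pi(t)\int K^2(v)\,\psi\big(t,s(v)-s'(v)\big)\,dv .$$

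Let $\|\cdot\|_t$ be the norm of its reproducing kernel Hilbert space (RKHS), and put

$$Q_t(s)=\frac{\pi(t)}2\int K(v)\,s(v)^\top H(t)s(v)\,dv .$$

Define

$$\kappa=\inf\Big\{\tfrac12\|g\|_t^2:\ t\in[0,1]^q,\ g-Q_t\text{ has a maximizer }s\text{ with }\lambda(t,s)\ge1\Big\}. \tag{3}$$

**Theorem 2.** *Assume (A1)–(A6), (K1) and $\rho\,\ell^{15}\to0$. Let $L=q\log(1/b)$, and let $u_n$ be the $e^{-1}$-quantile of $M_n$. Then $0<\kappa<\infty$, $u_n\sim(L/\kappa)^{1/3}$, and*

$$\lim_{n\to\infty}\mathbb P\big(3\kappa^{1/3}L^{2/3}(T_n-u_n)\le y\big)=\exp(-e^{-y}),\qquad y\in\mathbb R.$$

*In particular, $(N/L)^{1/3}\sup_{t\in\mathcal T_n}\lambda(t,\hat\theta(t)-\theta(t))\to\kappa^{-1/3}$ in probability.*

**Corollary 1.** *If $d=1$, $p=0$ and $\mathcal A=\{\pm1\}$, then*

$$\kappa=\min_t\frac{\pi(t)H(t)^2w(t)^3}{6\,\psi(t,1)\int K^2}.$$

**Remark 2.** We determine $u_n$ explicitly only to first order, which is not enough to calibrate a band. The procedure of the next section needs neither $u_n$, nor $\kappa$, nor (A6).

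## 4. Implementation

### 4.1. A wild bootstrap procedure

We simulate the finite-sample Gaussian statistic in place of its extreme value limit, as Wu and Zhao (2007) and Zhou (2010) do for mean and quantile curves. The drift is replaced by an estimated quadratic, obtained from second differences as in Cattaneo, Jansson and Nagasawa (2020).

Call finite sets $\mathcal T'\subset\mathcal T_n$ and $\mathcal B'\subset\mathcal B_R$ *admissible* if they have at most $n^C$ points, $0\in\mathcal B'$, and they are nets of $\mathcal T_n$ and $\mathcal B_R$ of mesh at most $b/r$ and $1/r$, respectively. Fix admissible sets and put $h=N^{-1/6}$.

1. Compute $\hat\theta_i=\hat\vartheta_{t}(v_i(t))$, where $t$ is the point of $\mathcal T_n$ nearest to $t_i$.

2. With $e_j$ the coordinate vectors of $\mathcal P$, compute
$$\hat{\mathbf H}_{jk}(t)=-\frac1{4Nh^2}\sum_{\iota,\iota'=\pm1}\iota\iota'\,\mathbb S(t,\hat\vartheta_t+\iota he_j+\iota'he_k).$$

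3. Draw i.i.d. standard normal $V_1,\dots,V_n$ and form
$$\mathbb G^*(t,s)=\frac1{\sqrt{Nh}}\sum_iV_iK_i(t)\big\{S_i(\hat\theta_i+hs(v_i))-S_i(\hat\theta_i)\big\}.$$

4. For $t\in\mathcal T'$, let $s^*(t)$ maximize $\mathbb G^*(t,s)-s^\top\hat{\mathbf H}(t)s/2$ over $\mathcal B'$. Put $T_n^*=\max_{t\in\mathcal T'}\lambda(t,s^*(t))$.

5. Let $\hat c_\alpha$ be the $(1-\alpha)$-quantile of $T_n^*$ under the conditional law $\mathbb P^*$ given the data.

**Theorem 3.** *Assume (A1)–(A5) and (K1). Then w.o.p.*

$$\sup_x|\mathbb P^*(T_n^*\le x)-\mathbb P(M_n\le x)|\le C\ell^4N^{-1/30}.$$

*For fixed $\alpha\in(0,1)$, the band*

$$|a^\top\{\hat\theta(t)-\theta(t)\}|\le\hat c_\alpha\,w(t)N^{-1/3}\quad\text{for all }t\in\mathcal T_n,\ a\in\mathcal A,$$

*has coverage probability $1-\alpha+O(\ell^4N^{-1/30}+\ell^3\rho^{1/5})$.*

A parametric model for $\theta$ can therefore be tested at asymptotic level at most $\alpha$ by checking whether one of its members lies in the band.

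### 4.2. The bandwidth

The coverage error is polynomially small for every $b=n^{-\gamma}$ with $1/(q+3p+3)<\gamma<1/q$. The lower endpoint is where bias and stochastic error balance, and undersmoothing by a power of $\log n$ already gives asymptotically exact coverage. For a local linear fit with $q=1$, the band then has width $n^{-2/7}$ up to logarithms. We do not claim that the exponents in Theorems 1 and 3 are sharp.

## 5. Proofs

### 5.1. The Gaussian field

Let $J(u,y)=I\{u\le y\}-I\{u\le0\}$, so that $\xi_i(z)=\sum_lW_{il}J(U_{il},X_i^\top z)$. We have

$$\int J(u,y)\,du=y,\qquad\int uJ(u,y)\,du=\frac{y^2}2,\qquad\int\{J(u,y)-J(u,y')\}^2du=|y-y'| .$$

Hence (A2) and (A4) give, for $|z|,|z'|\le\delta$ and $i\ne j$,

$$\begin{aligned}\mathbb E|\xi_i(z)|&\le C\delta,&\mathbb E\xi_i(z)&=-\tfrac12z^\top H_iz+O(\delta^3),\\ \mathbb E\xi_i(z)\xi_j(z')&=O(\delta^2),&\mathbb E\xi_i(z)\xi_i(z')&=\Gamma_i(z,z')+O(\delta^2).\end{aligned} \tag{4}$$

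Put $\nu_i(dx)=\sigma_i^2(x)\mathbb P(X_i\in dx)$ and $\Sigma_i=\int xx^\top\nu_i(dx)$. By (A3) and (4) the eigenvalues of $H_i$ are bounded below, and by (A2) so are those of $\Sigma_i$. By (A5), a ball of radius $Cb$ contains $O(N)$ design points, and

$$N^{-1}\sum_iK_i(t)|s(v_i)|^2\ge c|s|^2,\qquad Q(t,s)\ge c|s|^2,\qquad t\in\mathcal T_n . \tag{5}$$

Represent $B_i(z)=\int J(u,x^\top z)\,\mathbb W_i(du,dx)$, with independent white noises $\mathbb W_i$ of intensity $du\,\nu_i(dx)$. Each $B_i$ has stationary increments and is self-similar of index $1/2$. Shifting $\mathbb W_i$ by a function $\mathfrak h_i$ adds $\int J(u,x^\top z)\mathfrak h_i\,du\,d\nu_i$ to $B_i(z)$. In particular, for $\omega\in\mathbb R^d$ and on the set $|z|\le y$,

$$\begin{aligned}\mathfrak h_i&=I\{|u|\le y\}\,x^\top\Sigma_i^{-1}\omega&&\text{adds }\omega^\top z,&&\|\mathfrak h_i\|^2\le Cy|\omega|^2,\\ \mathfrak h_i&=I\{|u|\le y\}\,u\gamma_i(x)/\sigma_i^2(x)&&\text{adds }\tfrac12z^\top H_iz,&&\|\mathfrak h_i\|^2\le Cy^3.\end{aligned} \tag{6}$$

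By the Cameron–Martin theorem, the law of the noises shifted by $\mathfrak h=(\mathfrak h_i)$ has density $\exp\{\mathbb W(\mathfrak h)-\|\mathfrak h\|^2/2\}$. Here $\mathbb W(\mathfrak h)=\sum_i\int\mathfrak h_i\,d\mathbb W_i$ and $\|\mathfrak h\|^2=\sum_i\|\mathfrak h_i\|^2$.

The *windows* are the sets $I_j=\mathcal T_n\cap b(j+[0,1]^q)$, for integer vectors $j$, that have nonempty interior. There are at most $b^{-q}$ of them. The restrictions of $\mathbb Z$ to groups of windows whose indices are at sup-distance at least 3 are independent, since they involve different $B_i$.

**Lemma 1.** *(a) For $y\ge1$ and every window,*

$$\mathbb P\big(\mathbb Z(t,s)\ge-1\text{ for some }t\in I_j,\ |s|\ge y\big)\le Ce^{-cy^3}.$$

*(b) W.o.p., $|\mathbb Z(t,s)-\mathbb Z(t',s')|\le\ell^3r^{-1/2}$ for all points of $\mathcal T_n\times\mathcal B_R$ with $|t-t'|\le b/r$ and $|s-s'|\le1/r$.*

*Proof.* Since $K$ is Lipschitz and $\psi_i(z)\le C|z|$,

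$$\mathbb E\{\mathbb G(t,s)-\mathbb G(t',s')\}^2\le C\big(|s-s'|+|s||t-t'|/b\big). \tag{7}$$

By Dudley's bound, the supremum of $|\mathbb G|$ over $I_j\times\mathcal B_{2y}$ has mean at most $Cy^{1/2}$. The variances on this set are at most $Cy$. By Borell's inequality and (5), the shell $y\le|s|\le2y$ contributes at most $Ce^{-cy^3}$. Summing over dyadic shells gives (a).

The same two inequalities, applied on polynomially many boxes, bound the increments of $\mathbb G$ in (b) by $C\ell(R/r)^{1/2}$ w.o.p. The increments of $Q$ are $O(R^2/r)$. ∎

For $0<\eta\le1$, define the set of near-maximizers

$$\mathcal N(t)=\{s:\mathbb Z(t,s)\ge\max\mathbb Z(t,\cdot)-\eta^2\}.$$

As $\mathbb Z(t,0)=0$, Lemma 1(a) shows that the event $\Omega=\{\mathcal N(t)\subset\mathcal B_{R/2}\text{ for all }t\}$ holds w.o.p. Put

$$M^+_{j,a}=\sup_{t\in I_j}\max_{s\in\mathcal N(t)}\frac{a^\top s_0}{w(t)},\qquad M^-_{j,a}=\sup_{t\in I_j}\min_{s\in\mathcal N(t)}\frac{a^\top s_0}{w(t)},\qquad M^\pm=\max_{j,a}M^\pm_{j,a}.$$

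Then $M^-\le M_n\le M^+$. The next inequality underlies all three theorems. Cattaneo, Cox, Jansson and Nagasawa (2025) combined stationary increments with the Cameron–Martin theorem to prove that a single maximizer has a continuous distribution function. We need a quantitative bound, for near-maximizers, that loses no factor for the number of windows.

**Theorem 4.** *For $r^{-1/2}\le\eta\le1$ and all $x$,*

$$\mathbb P(M^-\le x+\eta,\ M^+\ge x-\eta)\le C\ell^3\eta .$$

*Proof.* We may assume $\ell^3\eta\le1$.

*Step 1: one window.* We show that, for each $j$ and $a$,

$$\mathbb P(M_{j,a}^+\ge x-\eta)\le(1+\ell^3\eta)\,\mathbb P(M_{j,a}^->x+\eta)+n^{-3}. \tag{8}$$

Put $\tau=(4+2\max w)\eta/|a|^2$ and $\omega_i=\tau H_ia+\eta a/\pi(t_i)$. Define $\tilde{\mathbb Z}$ as $\mathbb Z$, with $B_i(z)$ replaced by

$$B_i(z-\tau a)-B_i(-\tau a)+N^{-1/2}\omega_i^\top z .$$

The part $\tau H_ia$ of $\omega_i$ completes the square in $Q$. For the other part, (A5) and the symmetry of $K$ give

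$$N^{-1}\sum_iK_i(t)s(v_i)/\pi(t_i)=s_0+O(|s|/r).$$

Therefore, for some random $c(t)$ not depending on $s$,

$$|\tilde{\mathbb Z}(t,s)-\mathbb Z(t,s-\tau a)-\eta a^\top s_0-c(t)|\le C\eta R/r\le\eta^2/2,\qquad s\in\mathcal B_R . \tag{9}$$

Let $\mathcal E$ be the open set of $f\in C(I_j\times\mathcal B_R)$ with the following property: for some $t$, every $s$ with $f(t,s)\ge\max_{\mathcal B_R}f(t,\cdot)-\eta^2$ satisfies $a^\top s_0>(x+\eta)w(t)$. On $\Omega$, we have $\mathbb Z\in\mathcal E$ exactly when $M_{j,a}^->x+\eta$.

Suppose that $\Omega$ holds and $M^+_{j,a}\ge x-\eta$. By compactness there are $t\in I_j$ and $s^*\in\mathcal N(t)$ with $a^\top s_0^*\ge(x-\eta)w(t)$. Note that $s^*+\tau a\in\mathcal B_R$. If $s\in\mathcal B_R$ comes within $\eta^2$ of maximizing $\tilde{\mathbb Z}(t,\cdot)$ over $\mathcal B_R$, then (9) gives

$$-\eta^2\le\tilde{\mathbb Z}(t,s)-\tilde{\mathbb Z}(t,s^*+\tau a)\le2\eta^2+\eta\big(a^\top s_0-a^\top s_0^*-\tau|a|^2\big).$$

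Thus $a^\top s_0\ge a^\top s_0^*+\tau|a|^2-3\eta>(x+\eta)w(t)$, and so $\tilde{\mathbb Z}\in\mathcal E$.

By stationarity of increments and (6) with $y=2R$, the field $\tilde{\mathbb Z}$ on $I_j\times\mathcal B_R$ has the law of $\mathbb Z$ under a shift $\mathfrak h$. Only $O(N)$ indices need to be shifted, so $\|\mathfrak h\|^2\le CR\eta^2$. Splitting the Cameron–Martin density according to whether $\mathbb W(\mathfrak h)\le\ell\|\mathfrak h\|$, we obtain

$$\mathbb P(\tilde{\mathbb Z}\in\mathcal E)\le e^{\ell\|\mathfrak h\|}\,\mathbb P(\mathbb Z\in\mathcal E)+e^{-(\ell-\|\mathfrak h\|)^2/2}.$$

Since $\ell\|\mathfrak h\|\le C\ell^{5/2}\eta$, this proves (8).

*Step 2: all windows.* Let $p_j=\mathbb P(\max_aM^-_{j,a}>x+\eta)$ and $\Lambda=\sum_jp_j$. By (8), the event

$$E_{j,a}=\{M^+_{j,a}\ge x-\eta,\ M^-_{j,a}\le x+\eta\}$$

has probability at most $\ell^3\eta p_j+n^{-3}$. On the event in the theorem, some $E_{j,a}$ occurs together with

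$$E_j'=\{\max_{a'}M^-_{j',a'}\le x+\eta\text{ for all }j'\text{ with }|j'-j|_\infty\ge3\}.$$

These two events are independent. Split the indices $j'$ into the $3^q$ residue classes modulo 3, and keep the class with the largest sum of the $p_{j'}$. Its windows are independent, so $\mathbb P(E_j')\le\exp\{-3^{-q}(\Lambda-5^q)\}$. The probability in the theorem is therefore at most

$$C\ell^3\eta\,\Lambda e^{-3^{-q}\Lambda}+Cn^{-2}\le C\ell^3\eta. \qquad∎$$

In particular,

$$\sup_x\mathbb P(M_n=x)\le C\ell^3r^{-1/2}. \tag{10}$$

### 5.2. Two comparison lemmas

Fix admissible sets, $x\ge0$ and $\eta\in[r^{-1/7},1]$, and put $\epsilon=\eta^2/7$. For a function $f$ on $\mathcal T'\times\mathcal B'$, define

$$\Phi(f)=\max_{t}\Big\{\max_sf(t,s)-\max_{s:\,\lambda(t,s)\le x+\eta/2}f(t,s)\Big\},$$

$$\Psi(f)=\min_{t}\Big\{\max_sf(t,s)-\max_{s:\,\lambda(t,s)\ge x-\eta/2}f(t,s)\Big\},$$

with $\max\emptyset=-\infty$.

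**Lemma 2.** *We have*

$$\mathbb P(\Phi(\mathbb Z)\le5\epsilon)\le\mathbb P(M_n\le x)+C\ell^3\eta,\qquad\mathbb P(\Psi(\mathbb Z)\le5\epsilon)\le\mathbb P(M_n>x)+C\ell^3\eta .$$

*Proof.* Work on $\Omega$ and on the event of Lemma 1(b), where the increments are at most $\epsilon$.

Suppose $\Phi(\mathbb Z)\le5\epsilon$. Given $t\in\mathcal T_n$, take $t'\in\mathcal T'$ within $b/r$ of it. Some $s\in\mathcal B'$ with $\lambda(t',s)\le x+\eta/2$ satisfies

$$\mathbb Z(t,s)\ge\max_{\mathcal B'}\mathbb Z(t',\cdot)-6\epsilon\ge\max\mathbb Z(t,\cdot)-7\epsilon .$$

So $s\in\mathcal N(t)$, and $\lambda(t,s)\le x+\eta$ because $w$ is Lipschitz. Hence $M^-\le x+\eta$. In the same way, $\Psi(\mathbb Z)\le5\epsilon$ implies $M^+\ge x-\eta$. Both claims now follow from Theorem 4 and $M^-\le M_n\le M^+$. ∎

The next lemma uses the interpolation and stability argument of Chernozhukov, Chetverikov and Kato (2013), which Zhang and Cheng (2018) adapted to dependent data. Smoothed differences of maxima appear in Imaizumi and Otsu (2020), and nested smooth maxima in Peccati and Turchi (2021). We call a sequence $m$-dependent if subfamilies whose index sets are at distance at least $m$ are independent.

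**Lemma 3.** *Let*

$$\Xi(f)=\max_t\Big\{\max_{u\in A_t}f_u-\max_{u\in A_t'}f_u\Big\},$$

*where $t$ and $u$ range over at most $n^C$ values and the sets $A_t,A_t'$ are nonempty. Let $\zeta=\sum_i\zeta_i$ be a sum of centered $m$-dependent vectors, and let $Y$ be a centered Gaussian vector. Suppose that their covariance matrices differ entrywise by at most $\Delta_0$, and that*

$$|\zeta_{iu}|\le\Delta_1,\qquad\sum_i\mathbb E|\zeta_{iu}|\le\Delta_2,\qquad \ell m\Delta_1\le\epsilon .$$

*Then, for every fixed vector $\mu$ and every half-line $E$ with closed $3\epsilon$-neighborhood $E^{3\epsilon}$,*

$$\mathbb P(\Xi(\mu+\zeta)\in E)\le\mathbb P(\Xi(\mu+Y)\in E^{3\epsilon})+C\Big(\frac\ell\epsilon\Big)^2\Delta_0+C\Big(\frac\ell\epsilon\Big)^3(m\Delta_1)^2\Delta_2 .$$

*If $\zeta$ is instead a centered Gaussian vector, the bound holds without the last term.*

*Proof.* Put

$$F(f)=\frac1\beta\log\sum_t\frac{\sum_{u\in A_t}e^{\beta f_u}}{\sum_{u\in A_t'}e^{\beta f_u}},$$

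with $\beta=C\ell/\epsilon$ large enough that $|F-\Xi|\le\epsilon$. Take a smooth $g:\mathbb R\to[0,1]$ equal to 1 on $E^\epsilon$ and to 0 off $E^{2\epsilon}$, with $|g^{(k)}|\le C\epsilon^{-k}$ for $k\le3$. It suffices to compare expectations of $\varphi=g\circ F$.

Let $\omega_t$ be the $t$-th summand in $F$ divided by the whole sum. Let $\alpha_{tu}$ and $\alpha'_{tu}$ be the probability vectors in $u$ proportional to $e^{\beta f_u}$ on $A_t$ and on $A_t'$, respectively. Then

$$\partial_uF=\sum_t\omega_t(\alpha_{tu}-\alpha_{tu}'),\qquad\partial_u\omega_t=\beta\omega_t(\alpha_{tu}-\alpha'_{tu}-\partial_uF),$$

$$\partial_u\alpha_{tu'}=\beta\alpha_{tu'}(I\{u=u'\}-\alpha_{tu}),$$

and likewise for $\alpha'$. Each differentiation thus introduces a bounded number of factors that are probability vectors in the new index. It follows that

$$\sum_{u,u'}|\partial_{uu'}\varphi|\le C\beta^2,\qquad|\partial_{uu'u''}\varphi|\le\beta^3\Pi_{uu'u''},\qquad\sum_{u,u',u''}\Pi_{uu'u''}\le C,$$

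where each $\Pi_{uu'u''}$ is a polynomial of bounded degree in $\omega,\alpha,\alpha'$ with nonnegative coefficients. If $f$ moves by $O(m\Delta_1)=O(1/\beta)$ in sup-norm, these weights change by bounded factors. The same is then true of $\Pi_{uu'u''}(f)$, and we call this property stability.

Take $Y$ independent of $(\zeta_i)$, and put $f_y=\mu+\sqrt y\,\zeta+\sqrt{1-y}\,Y$. Gaussian integration by parts gives

$$2\frac d{dy}\mathbb E\varphi(f_y)=\frac1{\sqrt y}\sum_{i,u}\mathbb E[\zeta_{iu}\partial_u\varphi(f_y)]-\sum_{u,u'}\operatorname{cov}(Y_u,Y_{u'})\,\mathbb E\partial_{uu'}\varphi(f_y).$$

Let $\zeta_i'=\sum_{|j-i|\le m}\zeta_j$ and $f^{(i)}=f_y-\sqrt y\sum_{|j-i|\le2m}\zeta_j$. Since $\zeta_i$ is centered and independent of $f_y-\sqrt y\,\zeta_i'$,

$$\frac1{\sqrt y}\mathbb E[\zeta_{iu}\partial_u\varphi(f_y)]=\sum_{u'}\int_0^1\mathbb E\big[\zeta_{iu}\zeta'_{iu'}\,\partial_{uu'}\varphi(f_y-v\sqrt y\,\zeta_i')\big]\,dv .$$

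Replace the argument of $\partial_{uu'}\varphi$ by $f^{(i)}$, which is independent of $(\zeta_i,\zeta_i')$. Factor the expectation, and then replace $f^{(i)}$ by $f_y$. By stability and independence, each replacement costs at most

$$C\beta^3(m\Delta_1)^2\,\mathbb E|\zeta_{iu}|\sum_{u',u''}\mathbb E\Pi_{uu'u''}(f^{(i)})\le C\beta^3(m\Delta_1)^2\,\mathbb E|\zeta_{iu}|\sum_{u',u''}\mathbb E\Pi_{uu'u''}(f_y).$$

Summing over $i$ and then over $u$ gives $C\beta^3(m\Delta_1)^2\Delta_2$. Since $\sum_i\mathbb E\zeta_{iu}\zeta_{iu'}'=\operatorname{cov}(\zeta_u,\zeta_{u'})$, the remaining terms total at most $C\beta^2\Delta_0$ in absolute value. Integrating over $y\in[0,1]$ proves the first claim. For Gaussian $\zeta$, integrate by parts in both terms. ∎

Both $\Phi$ and $-\Psi$ have the form $\Xi$, once the indices $t$ with an empty set are discarded. If no index remains, then $\Psi=\infty$ and no comparison is needed.

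### 5.3. Proof of Theorem 1

Let $m=\lceil\ell^2\rceil$ and $\tilde D_i=D_i^{(m)}$, with fresh copies of the innovations for each $i$. The $\tilde D_i$ are $m$-dependent and have the same marginal laws as the $D_i$.

Consider a variable $Y_i$ that is a polynomial, of bounded degree and with bounded coefficients, in the $W_{il}$ and in boundedly many indicators $I\{U_{il}\le X_i^\top z+u\}$ with bounded deterministic $z,u$. Let $\tilde Y_i$ be the same function of $\tilde D_i$. By (2), $|D_i-\tilde D_i|\le\chi^{m/2}$ except with probability $C\chi^{m/2}$. On this event, an indicator can change only if $|U_{il}-X_i^\top z-u|\le C\chi^{m/2}$. Hence (A2) gives

$$\mathbb E|Y_i-\tilde Y_i|\le C\chi^{m/2}. \tag{11}$$

Apply Bernstein's inequality to the $\tilde Y_i$ in each residue class modulo $m$. Together with (11), this shows that w.o.p.

$$\Big|\sum_i(Y_i-\mathbb EY_i)\Big|\le C\ell^4\Big\{1+\Big(\sum_i\mathbb E|Y_i|\Big)^{1/2}\Big\}. \tag{12}$$

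Let $\vartheta_t$ be the Taylor polynomial of degree $p$ of $v\mapsto\theta(t+bv)$. Put

$$z_i(t,s)=\vartheta_t(v_i)-\theta(t_i)+s(v_i)/r,\qquad\mathbb M(t,s)=\frac1r\sum_iK_i(t)\,\xi_i(z_i(t,s)).$$

Then $r\mathbb M(t,s)$ equals $\mathbb S(t,\vartheta_t+s/r)$ up to a term not depending on $s$. So $\hat s(t)=r(\hat\vartheta_t-\vartheta_t)$ maximizes $\mathbb M(t,\cdot)$ over a set lying between $\mathcal B_R$ and $\mathcal B_{2C_1r}$, and $T_n=\sup_t\lambda(t,\hat s(t))$.

When $K_i(t)\ne0$, (A1) gives $rz_i(t,s)=s(v_i)+O(\rho)$. By (4),

$$\mathbb E\mathbb M(t,s)=-Q(t,s)+O\big(\rho(1+|s|)+(1+|s|)^3/r\big). \tag{13}$$

**Lemma 4.** *W.o.p., the following hold throughout $\mathcal T_n\times\mathcal B_{2C_1r}$:*

*(a) $|\mathbb M(t,s)-\mathbb M(t',s')|\le C\ell^4/r$ whenever $|t-t'|,|s-s'|\le n^{-3}$;*

*(b) $|\mathbb M(t,s)-\mathbb E\mathbb M(t,s)|\le C\ell^4(1+|s|)^{1/2}$;*

*(c) $|\hat s(t)|\le R$.*

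*Proof.* Take a net of mesh $n^{-3}$, and note that $b\ge1/n$. Within distance $2n^{-3}$ of a net point $(t,s)$, the weights $K_i$ and the relevant $z_i$ change by $O(n^{-2})$. So $r\mathbb M$ changes by at most

$$C+C\,\#\{(i,l):|U_{il}-X_i^\top z_i(t,s)|\le Cn^{-2},\ |v_i|\le2\}.$$

The count has mean $O(1/n)$, and by (12) it is $O(\ell^4)$ w.o.p. This proves (a), and the same bound for $\mathbb E\mathbb M$.

At the net points, (b) follows from (12), since $\sum_iK_i\mathbb E|\xi_i(z_i)|\le Cr^2(1+|s|)$. It extends to all points by (a).

Finally, (A3) and (5) give $\mathbb E\mathbb M(t,s)\le C-c|s|^2$, and (13) gives $\mathbb E\mathbb M(t,0)\ge-C$. As $\mathbb M(t,\hat s)\ge\mathbb M(t,0)$, (b) yields $|\hat s|^2\le C\ell^4(1+|\hat s|)^{1/2}$. Thus $|\hat s|\le C\ell^{8/3}\le R$. ∎

*Proof of Theorem 1.* Both statistics are nonnegative, so let $x\ge0$. Put $\eta=\ell r^{-1/7}+\rho^{1/5}$ and $\epsilon=\eta^2/7$. We may assume $\ell^3\eta\le1$. On admissible sets of mesh $n^{-3}$, define

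$$\zeta_i(t,s)=r^{-1}K_i(t)\{\tilde\xi_i(z_i)-\mathbb E\xi_i(z_i)\},\qquad f=-Q+\sum_i\zeta_i .$$

By (11), (13) and Lemma 4(a), w.o.p. $|\mathbb M(t,s)-f(t',s')|\le\epsilon$ whenever the net point $(t',s')$ is within $n^{-3}$ of $(t,s)\in\mathcal T_n\times\mathcal B_R$ in each argument.

By Lemma 4(c), each $(t,\hat s(t))$ has such a neighbor $(t',s')$. The point $s'$ comes within $2\epsilon$ of maximizing $f(t',\cdot)$, and $|\lambda(t',s')-\lambda(t,\hat s(t))|\le\eta/2$. Hence, w.o.p.,

$$T_n\le x\ \Rightarrow\ \Phi(f)\le2\epsilon,\qquad T_n>x\ \Rightarrow\ \Psi(f)\le2\epsilon. \tag{14}$$

We apply Lemma 3 with $\mu=-Q$ and $Y=\mathbb G$. By (4), we can take $\Delta_1=C/r$ and $\Delta_2=CRr$.

To bound $\Delta_0$, note that $\Gamma_i$ is Lipschitz and homogeneous of degree one. By (4), the diagonal terms in the covariance of $\sum_i\zeta_i$ therefore reproduce the covariance of $\mathbb G$ up to $O(\rho+R^2/r)$. There are $O(Nm)$ nonzero off-diagonal terms, and by (4) and (11) each is $O(R^2/r^4)$. So $\Delta_0\le C(\rho+\ell^8/r)$.

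The error in Lemma 3 is then at most

$$C\ell^2\eta^{-4}(\rho+\ell^8/r)+C\ell^{10}\eta^{-6}/r\le C\ell^3\eta .$$

Combining (14) with Lemmas 3 and 2 gives

$$\mathbb P(T_n\le x)\le\mathbb P(M_n\le x)+C\ell^3\eta,\qquad\mathbb P(T_n>x)\le\mathbb P(M_n>x)+C\ell^3\eta . \qquad∎$$

### 5.4. Proof of Theorem 2

We use the following large deviation principle [Chevet (1983); see also Baldi (2020)]. Suppose that centered Gaussian elements $Y_n$ of a separable Banach space converge weakly to $Y$, and that $\tau_n\to\infty$. Then $Y_n/\tau_n$ satisfies the large deviation principle with speed $\tau_n^2$ and rate $\frac12\|\cdot\|^2$, where $\|\cdot\|$ is the RKHS norm of $Y$. We also recall that the RKHS of a restricted field consists of the restrictions of RKHS functions, with the least norm of an extension.

Let $R_0$ be a large constant. For a union $I$ of windows, let $P_I(\tau)$ be the probability that, for some $t\in I$, the function $\mathbb G(t,\cdot)-\tau Q(t,\cdot)$ has a maximizer $s$ over $\mathcal B_{R_0}$ with $\lambda(t,s)>1$.

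**Lemma 5.** *We have $0<\kappa<\infty$. If $R_0$ is large enough and $\tau_n\to\infty$, then:*

*(a) $\limsup\tau_n^{-2}\log\max_jP_{I_j}(\tau_n)\le-\kappa$.*

*(b) For each $\delta\in(0,1)$ there is $t\in[0,1]^q$ such that $\liminf\tau_n^{-2}\log P_{I_{j_n}}(\tau_n)\ge-\kappa-\delta$ for every sequence of windows converging to $t$.*

*Proof.* Consider cubes $t^{(n)}+b[0,1]^q\subset\mathcal T_n$ with $t^{(n)}\to t$. Every window lies in a cube of this size inside $\mathcal T_n$. The fields $(u,s)\mapsto\mathbb G(t^{(n)}+bu,s)$ are tight in $C([0,1]^q\times\mathcal B_{R_0})$ by (7). Their covariances converge by (A5) and (A6). They therefore converge weakly to a Gaussian field whose section at each $u$ has the law of $G_t$. Also $Q(t^{(n)}+bu,s)\to Q_t(s)$ uniformly.

We need three facts about the RKHS of $G_t$.

1. We have $|g(s)|\le C\|g\|_t|s|^{1/2}$, while $Q_t(s)\ge c|s|^2$.

2. If $s$ maximizes $g-Q_t$ and $y>0$, then $ys$ maximizes $y^2g(\cdot/y)-Q_t$. By self-similarity, $\|y^2g(\cdot/y)\|_t^2=y^3\|g\|_t^2$.

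3. The function $\omega^\top s_0$ agrees on $\mathcal B_y$ with an element of norm at most $C|\omega|y^{1/2}$.

To see fact 3, use (6) with the vectors $N^{-1/2}\omega/\pi(t_i)$. This gives functions with that norm bound for $\mathbb G(t^{(n)},\cdot)$, and they converge to $\omega^\top s_0$ on $\mathcal B_y$. A bound $\|g\|\le A$ is equivalent to

$$\Big\{\sum_kc_kg(s^k)\Big\}^2\le A^2\operatorname{var}\Big\{\sum_kc_kG(s^k)\Big\}$$

for all finite sums, so it passes to the limit.

A maximizer $s$ of $g-Q_t$ has $Q_t(s)\le g(s)$. By fact 1, $\|g\|_t\ge c|s|^{3/2}$, and so $\kappa>0$.

For finiteness, take $z\in\mathbb R^d$ with $\lambda(t,z)\ge1$, and apply fact 3 with $\omega=\pi(t)H(t)z$ and large $y$. On $\mathcal B_y$ we have $g(s)-Q_t(s)=Q_t(z)-Q_t(s-z)$. Outside $\mathcal B_y$ we have $g(s)\le C|\omega||s|<Q_t(s)$. So $z$ is a maximizer, and $\kappa<\infty$.

By fact 1, we can choose $R_0$ so that $g-Q_t<0$ outside $\mathcal B_{R_0/2}$ whenever $\frac12\|g\|_t^2\le\kappa+1$.

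(a) Pass to a subsequence along which the maximizing windows converge to some $t$, and fix $\delta\in(0,1)$. Let $\mathcal F$ be the closed set of $f\in C([0,1]^q\times\mathcal B_{R_0})$ such that some section $f(u,\cdot)$ has a maximizer $s$ with $\lambda(t,s)\ge1-\delta$. For large $n$, the event defining $P_{I_j}(\tau_n)$ implies that the rescaled field $\mathbb G/\tau_n-Q$ lies in $\mathcal F$.

Suppose that $g-Q_t\in\mathcal F$ and $\frac12\|g\|^2\le\kappa$. Extend the relevant section of $g$ to $\mathcal P$ with norm at most $\|g\|$. By the choice of $R_0$, its maximizer over $\mathcal B_{R_0}$ is a global one. Fact 2 and (3) then give $\frac12\|g\|^2\ge(1-\delta)^3\kappa$. Apply the large deviation upper bound and let $\delta\to0$.

(b) By (3) and fact 2, there are $t$, $g$, $a\in\mathcal A$ and a maximizer $s^*$ of $g-Q_t$ such that $\frac12\|g\|_t^2<\kappa+\delta$ and $a^\top s^*_0>w(t)$. By fact 3, we can add a small positive multiple of $a^\top s_0$ to $g$ on $\mathcal B_{R_0}$ while keeping the norm bound. Every maximizer of the new $g-Q_t$ over $\mathcal B_{R_0}$ then has $a^\top s_0\ge a^\top s_0^*$.

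By compactness, all maximizers of all functions in a small uniform neighborhood of $g-Q_t$ have $a^\top s_0>\{a^\top s_0^*+w(t)\}/2$. Apply the large deviation lower bound to this neighborhood and to $\mathbb G(t',\cdot)$ for any $t'\in I_{j_n}$. Continuity of $w$ gives (b). ∎

*Proof of Theorem 2.* By Theorem 1, it suffices to treat $M_n$. Let $F$ be its distribution function, and let $M_I$ be defined as $M_n$ with $t$ restricted to $I$.

Fix an integer $k\ge5$ and a residue $j_0$, which may depend on $n$. Call $I_j$ a *separator* if some coordinate of $j$ equals $j_0$ or $j_0+1$ modulo $k$. The other windows form *blocks* of at most $(k-2)^q$ windows, and the fields on different blocks are independent. Below, $\mathcal I$ is either the family of all windows or the family of all blocks.

*Step 1: logarithmic asymptotics.* By self-similarity, the field $\mathbb Z(t,xs)$ has the law of $x^{1/2}\{\mathbb G(t,s)-x^{3/2}Q(t,s)\}$. By Lemma 1(a), if $R_0$ is large enough, then

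$$\sum_{I\in\mathcal I}|\mathbb P(M_I>x)-P_I(x^{3/2})|\le Ce^{L-cR_0^3x^3}\to0 \tag{15}$$

uniformly for $x^3\ge L/(2\kappa)$.

There are at most $e^L$ windows. For any point of $[0,1]^q$, at least $c_ke^{(1-\delta)L}$ members of $\mathcal I$ contain a window within distance $b^\delta$ of it. So Lemma 5 gives

$$\phi_n(\sigma):=\frac1L\log\sum_{I\in\mathcal I}P_I(\sigma L^{1/2})\longrightarrow1-\kappa\sigma^2,\qquad\sigma>0. \tag{16}$$

*Step 2: ratios of tails.* By the second line of (6), the function $Q$ on $I\times\mathcal B_{R_0}$ is produced by a shift $\mathfrak h_I$ with $\|\mathfrak h_I\|^2\le C_k$. The Cameron–Martin formula gives

$$P_I(\tau)=e^{-\tau^2\|\mathfrak h_I\|^2/2}\,\mathbb E\big[e^{-\tau\mathbb W(\mathfrak h_I)};E_I\big],$$

where $E_I$ is the event defining $P_I(0)$. Laplace transforms are log-convex, and so are sums of log-convex functions. Hence $\phi_n(\sigma)+C_k\sigma^2$ is smooth and convex.

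When differentiable convex functions converge pointwise to a differentiable function on an open interval, their derivatives converge locally uniformly [Rockafellar (1970), Theorem 25.7]. So (16) implies $\phi_n'(\sigma)\to-2\kappa\sigma$ locally uniformly. By the mean value theorem, whenever $x_n^3\sim x_n'^{\,3}\sim L/\kappa$,

$$\log\frac{\sum_IP_I(x_n^{3/2})}{\sum_IP_I(x_n'^{\,3/2})}=-(\kappa+o(1))(x_n^3-x_n'^{\,3}). \tag{17}$$

*Step 3: the centering.* Let $\Lambda(x)=\sum_j\mathbb P(M_{I_j}>x)$. The union bound and independence within residue classes modulo 3 give

$$1-\Lambda(x)\le F(x)\le\exp\{-3^{-q}\Lambda(x)\}.$$

By (10), $F(u_n)\to e^{-1}$, so $c\le\Lambda(u_n)\le C$. Since $\Lambda$ is monotone, (15) and (16) force $u_n^3\sim L/\kappa$.

Put $x_n=u_n+y/(3\kappa^{1/3}L^{2/3})$, so that $\kappa(x_n^3-u_n^3)\to y$. By (15) and (17), $\Lambda(x_n)=e^{-y}\Lambda(u_n)+o(1)$. In particular, $\Lambda(x_n)$ is bounded.

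*Step 4: independent blocks.* Each window is a separator for at most $2q$ of the $k$ values of $j_0$. We can therefore choose $j_0$ so that the separators contribute at most $C_y/k$ to $\Lambda(u_n)+\Lambda(x_n)$.

Let $\Lambda_k(x)$ be the sum of $\mathbb P(M_I>x)$ over the blocks. For $x\in\{u_n,x_n\}$ this sum is bounded, and its largest term tends to zero by Lemma 1(a). Independence of the blocks gives

$$|F(x)-e^{-\Lambda_k(x)}|\le C_y/k+o(1),\qquad x\in\{u_n,x_n\}.$$

At $x=u_n$, this shows $\Lambda_k(u_n)=1+O(1/k)+o(1)$. By (15) and (17) for the blocks, $\Lambda_k(x_n)=e^{-y}\Lambda_k(u_n)+o(1)$. Letting $n\to\infty$ and then $k\to\infty$ gives $F(x_n)\to\exp(-e^{-y})$. ∎

*Proof of Corollary 1.* Here $G_t$ is a two-sided Brownian motion with variance parameter $V=\pi(t)\psi(t,1)\int K^2$. Thus $\|g\|_t^2=V^{-1}\int g'^2$, and $Q_t(s)=As^2/2$ with $A=\pi(t)H(t)$.

If $s>0$ maximizes $g-Q_t$, then $\int_y^s(g'(u)-Au)\,du\ge0$ for $0\le y\le s$. Integrating over $y$ gives $\int_0^sug'(u)\,du\ge As^3/3$. By the Cauchy–Schwarz inequality, $\int g'^2\ge A^2s^3/3$. Equality holds for $g'(u)=AuI\{0\le u\le s\}$, for which $s$ is a maximizer. The case $s<0$ is symmetric. Take $|s|=w(t)$ in (3). ∎

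### 5.5. Proof of Theorem 3

All statements about the data in this proof hold w.o.p. Note that $h=r^{-1/2}$.

*The drift.* Let $y=rh=r^{1/2}$. By (13) and Lemma 4(b), $\mathbb M=-Q+O(y)$ on $\mathcal T_n\times\mathcal B_{3y}$. The entry $\hat{\mathbf H}_{jk}(t)$ is a second difference of $-\mathbb M(t,\cdot)$ at $\hat s(t)$ with step $y$, divided by $4y^2$. Second differences are exact for the quadratic $Q$. Hence

$$|s^\top\hat{\mathbf H}(t)s/2-Q(t,s)|\le CR^2r^{-1/2},\qquad t\in\mathcal T_n,\ s\in\mathcal B_R. \tag{18}$$

*The covariance.* By Lemma 4(c) and (A1), $\max_i|\hat\theta_i-\theta(t_i)|\le CR/r$. Fix two net points $(t,s)$ and $(t',s')$, and put $z_i=s(v_i(t))$ and $z_i'=s'(v_i(t'))$.

We have $S_i(\hat\theta_i+hz_i)-S_i(\hat\theta_i)=\xi_i(hz_i)$ unless some $U_{il}$ lies within $CR/r$ of $0$ or of $hX_i^\top z_i$. By (12), this happens for at most $CNR/r$ of the indices with $K_i(t)\ne0$. The same holds at $(t',s')$. So, up to $O(R/(rh))$, the conditional covariance of $\mathbb G^*$ at the two points is

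$$\frac1{Nh}\sum_iK_i(t)K_i(t')\,\xi_i(hz_i)\,\xi_i(hz_i').$$

By (12), this differs from its mean by $O(\ell^4R^{1/2}(Nh)^{-1/2})$. By (4), its mean differs from the covariance of $\mathbb G$ by $O(hR^2)$. Thus the covariances of $\mathbb G^*$ and $\mathbb G$ differ by at most $\Delta_0=C\ell^6r^{-1/2}$ on the nets.

*The comparison.* Take $\eta=\ell r^{-1/10}$ and $\epsilon=\eta^2/7$. By (18), each $s^*(t)$ comes within $2\epsilon$ of maximizing $f(t,\cdot)$, where $f=\mathbb G^*-Q$. So (14) holds with $T_n^*$ in place of $T_n$. The Gaussian case of Lemma 3, applied conditionally on the data, and Lemma 2 give

$$\sup_x|\mathbb P^*(T_n^*\le x)-\mathbb P(M_n\le x)|\le C\ell^2\eta^{-4}\Delta_0+C\ell^3\eta\le C\ell^4N^{-1/30}.$$

*The coverage.* Let $F$ be the distribution function of $M_n$. Let $\delta=C(\ell^4N^{-1/30}+\ell^3\rho^{1/5})$ bound the last display, the error in Theorem 1 and the atoms in (10). We may assume $\delta<\min(\alpha,1-\alpha)$. Then, w.o.p.,

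$$F^{-1}(1-\alpha-\delta)\le\hat c_\alpha\le F^{-1}(1-\alpha+\delta).$$

Both bounds are deterministic, so Theorem 1 and (10) give $|\mathbb P(T_n\le\hat c_\alpha)-(1-\alpha)|\le3\delta+n^{-1}$. ∎
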